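\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\lam}{\lambda}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sK}{\mathsf K}
\newcommand{\sG}{\mathsf G}
\newcommand{\one}{\mathbf 1}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Multi-solitons for Vlasov--Poisson]{Multi-solitons made of BGK waves\\ for the Vlasov--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

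\begin{abstract}
We construct solutions of the Vlasov--Poisson system on the line which converge exponentially to a superposition of localized BGK waves with different speeds. If the plasma at infinity and between the waves is spectrally stable, the amplitudes and the relative speeds are arbitrary, and the waves may be unstable or discontinuous. For electron holes in a Maxwellian plasma, such a solution is unique if and only if none of the holes has a growing mode.
\end{abstract}
\maketitle

\section{Introduction}

In one space dimension, a collisionless plasma with finitely many species, of charges $q_\alpha$ and masses $m_\alpha$, is described by the Vlasov--Poisson system
\begin{equation}\label{VP}
\p_tf_\alpha+v\p_xf_\alpha+a_\alpha E\,\p_vf_\alpha=0,\qquad \p_xE=\rho_b+\rho[f],\qquad E(t,\pm\infty)=0 .
\end{equation}
Here $(x,v)\in\R^2$, $a_\alpha=q_\alpha/m_\alpha$, and the constant $\rho_b$ is the charge of a fixed background. The charge and the current of $f=(f_\alpha)$ are
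\[
\rho[f]=\sum_\alpha q_\alpha\int f_\alpha\,dv,\qquad J[f]=\sum_\alpha q_\alpha\int vf_\alpha\,dv .
\]
By a \emph{solution} we mean a distributional solution such that $E$ is bounded and Lipschitz in $(t,x)$, $f$ is continuous in time with values in $L^1_{loc}$, and $0\le f_\alpha\le C\jv^{-3}$, where $\jv=(1+v^2)^{1/2}$. The characteristics are then classical and they transport $f$. For a function or a measure $g=(g_\alpha)$ on $\R^2$ we put
\[
\|g\|_*=\sum_\alpha\iint\jv\,d|g_\alpha| .
\]

Bernstein, Greene and Kruskal \cite{BGK} discovered that \eqref{VP} has a very large set of travelling waves. Existence criteria for solitary waves and shocks are given by Suzuki, Takayama and Zhang \cite{STZ}. In this paper, a \emph{wave} of speed $c$ is a solution $(\bar F(x-ct,v),\bar E(x-ct))$ such that $\p_v\bar F(x,\cdot)$ is a measure with
\begin{equation}\label{H1}
\sup_x\int\jv^3\,|\p_v\bar F|(x,dv)<\infty,
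\end{equation}
and such that, for some $\kappa>0$ and some \emph{end states} $\mu^\pm(v)$,
\begin{equation}\label{H2}
|\bar E(x)|+\int\jv^2|\bar F(x,v)-\mu^\pm(v)|\,dv\le Ce^{-\kappa|x|},\qquad \pm x\ge0 .
\end{equation}
We allow $\mu^-\ne\mu^+$, as for a collisionless shock or double layer.

The basic example is the \emph{electron hole} \cite{Sch,Hut}. Take one species with $q=-1$, $m=1$, $\rho_b=1$, and let $\mu(v)=(2\pi)^{-1/2}e^{-v^2/2}$. Let the speed $c$ satisfy the screening condition
\begin{equation}\label{screen}
\kappa_c^2:=-\,\mathrm{p.v.}\!\int\frac{\mu'(v)}{v-c}\,dv>0
\end{equation}
(numerically, $|c|<1.30\ldots$). An electron hole is a travelling solution with $\bar E=-\phi'$ and
\begin{equation}\label{hole}
\bar F(x,v)=\begin{cases}\mu\big(c+\sgn(v-c)\sqrt{2H}\big),&H>0,\\ h(-H),&H\le0,\end{cases}
\qquad H=\tfrac12(v-c)^2-\phi(x).
\end{equation}
Here $\phi\in C^2$ is even, $\phi'<0$ on $(0,\infty)$, $\phi(\infty)=0$, and $h\ge0$ is a $C^1$ function with $h(0)=\mu(c)$. We check in Section~\ref{secholes} that holes exist at every such speed, that their amplitude can be arbitrarily large, and that they satisfy \eqref{H1}--\eqref{H2}.

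Our purpose is to decide whether several waves with different speeds can form the final state of an exact solution. Such states are commonly seen in simulations and in space plasmas \cite{Hut,Carril}. Approximate superpositions of small periodic BGK waves were studied by Buchanan and Dorning \cite{BD} and by Lancellotti and Dorning \cite{LD}. The rigorous theory has mostly dealt with one wave at a time: see Guo and Strauss \cite{GS} for the instability of solitary waves and shocks, and \cite{Lin,GL,BGHP} for periodic waves. Solutions with prescribed behaviour at $t=+\infty$ and a \emph{vanishing} limit field were built by Caglioti and Maffei \cite{CM} and by Hwang and Vel\'azquez \cite{HV}. We know of no earlier construction of multi-solitons for \eqref{VP}, even from small waves.

For dispersive equations there are many such constructions, starting with Merle \cite{Merle} and Martel \cite{Martel}. Unstable solitons are treated in \cite{CMM,Combet,CoMa}, and the quasilinear water-waves system, for small stable waves, by Ming, Rousset and Tzvetkov \cite{MRT}. These proofs use a linearized energy which is coercive up to finitely many directions. One can do without it when the relative speeds are large \cite{CLC}.

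Three features of \eqref{VP} obstruct these methods. First, a hole is not a monotone function of the particle energy, so the energy--Casimir method gives no coercive functional. Second, the waves are rough: if $c\neq0$, the function \eqref{hole} has a square root singularity on $H=0$, and $\p_v\bar F\notin L^2_{loc}$. Third, with charges of both signs, a nondegenerate extremum of the potential is a hyperbolic point for some species. Derivatives of a perturbation may then grow faster than the interaction of the waves decays.

Let us fix $N\ge2$ waves $(\bar F_j,\bar E_j)$ with speeds $c_1<\dots<c_N$ and a common $\kappa$. We assume that they fit together: the $j$th wave has the end state $\mu_{j-1}$ on the left and $\mu_j$ on the right. Given $x_1,\dots,x_N\in\R$, we set
\begin{equation}\label{M}
\begin{gathered}
F_j=\bar F_j(x-c_jt-x_j,v),\qquad E_j=\bar E_j(x-c_jt-x_j),\\
M=\sum_{j=1}^NF_j-\sum_{j=1}^{N-1}\mu_j,\qquad E_M=\sum_{j=1}^NE_j .
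\end{gathered}
\end{equation}
The dispersion function of a homogeneous state $\mu$ is
\[
D_\mu(\lam,\xi)=1+\sum_\alpha\frac{q_\alpha^2}{m_\alpha}\int\frac{\mu_\alpha(v)}{(\lam+i\xi v)^2}\,dv,\qquad \re\lam>0,\quad\xi\in\R .
\]
The state is \emph{spectrally stable} if $D_\mu$ has no zero. The Maxwellian is an example \cite{Penrose}. Let $\ga_0\ge0$ be the smallest number such that none of $D_{\mu_0},\dots,D_{\mu_N}$ vanishes for $\re\lam>\ga_0$, and let
\[
\ga_*=\frac\kappa2\min_j(c_{j+1}-c_j).
\]

\begin{theorem}\label{th1}
Assume that $\ga_0<\ga_*$, which always holds if the end states are spectrally stable. For every $\ga\in(\ga_0,\ga_*)$ there exist $T$ and a solution $(f,E)$ of \eqref{VP} on $[T,\infty)$ such that
\begin{equation}\label{conv}
\|f(t)-M(t)\|_*+\|E(t)-E_M(t)\|_{W^{1,1}(\R)}\le Ce^{-\ga t},\qquad t\ge T .
\end{equation}
\end{theorem}

A solution satisfying \eqref{conv} will be called a \emph{multi-soliton of rate $\ga$}. The only spectral assumption in Theorem~\ref{th1} concerns the homogeneous states. Nothing is assumed on the spectrum of the waves, on their size, or on the trapped and reflected particles.

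The proof has two parts. As in \cite{CM}, the unknown is the electric field, and $f$ is obtained by transport from $t=+\infty$. In the first part we study the linearized equation for the field. It has the form $(I-K)u=h$, where $K$ is an integral operator on $L^1$ which depends only on the positions of the particles. For one wave, $I-K$ is a backward version of the dielectric operator (compare \cite{Lin,BGHP}). Fredholm theory shows that it is onto, with a finite dimensional kernel, on a space of functions decaying like $e^{-\ga t}$. We pass to $N$ waves with a slowly varying partition of unity $\sum\chi_j^2=1$. This localization comes from \cite{MMT,Martel}, and is applied in this form to a linearized problem in \cite{MRT}. We apply it to inverses instead of energies.

In the second part we treat the nonlinear term by keeping the true characteristics in $K$. This changes $K$ only slightly in operator norm, whatever the Lyapunov exponents of the particles are, and Schauder's theorem gives a solution.

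The same tools describe the set of all multi-solitons. In the frame of a wave, the linearized system is
\begin{equation}\label{lin}
\p_tg_\alpha+(v-c)\p_xg_\alpha+a_\alpha\bar E\,\p_vg_\alpha=-a_\alpha u\,\p_v\bar F_\alpha,\qquad \p_xu=\rho[g].
\end{equation}
For the $j$th wave, let $\cN_j(\ga)$ be the space of real solutions on $t\ge0$, with $g$ a weakly continuous family of measures, such that $\|g(t)\|_*+\|u(t)\|_{L^1}=O(e^{-\ga t})$. A number $\lam$ with $\re\lam>0$ is a \emph{decay exponent} if \eqref{lin} has a nonzero solution $e^{-\lam t}(g_0,u_0)$ with $\|g_0\|_*+\|u_0\|_{L^1}<\infty$. A \emph{growing mode} is such a solution with $e^{\lam t}$ in place of $e^{-\lam t}$. Finally, let $\Lambda\ge0$ be the infimum of the $\Lambda'$ such that the characteristic flow of every species in every field $E_j$ has Lipschitz constant $O(e^{\Lambda'|\tau|})$ over a time $\tau$.

\begin{theorem}\label{th2}
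Let $\ga\in(\ga_0,\ga_*)$.
\begin{enumerate}
\item If some wave has a decay exponent with $\re\lam>\ga$, there is a continuum of multi-solitons of rate $\ga$, no two of which agree for all large times.
\end{enumerate}
Assume in addition that the $\bar F_j$ are uniformly H\"older continuous on $\R^2$.
\begin{enumerate}\setcounter{enumi}{1}
\item For every multi-soliton of rate $\ga$, the function $f$ is continuous and $\|f(t)-M(t)\|_{L^\infty}$ decays exponentially. If $\Lambda=0$ and $|\p_{x,v}^\beta\bar F_j|\le C_\beta\jv^{-3}$ for all $\beta$ and $j$, then $f$ is $C^\infty$.
\item Suppose that $\ga>\Lambda$ and that no decay exponent has real part $\ga$. Then $d=\sum_j\dim\cN_j(\ga)$ is finite. There are $r_0,C>0$ and, for every large $T$, multi-solitons $(f^{T,n},E^{T,n})$ of rate $\ga$ on $[T,\infty)$, indexed by $n\in\R^d$ with $|n|\le r_0$, such that
\[
C^{-1}|n-n'|\le\sup_{t\ge T}e^{\ga(t-T)}\|E^{T,n}(t)-E^{T,n'}(t)\|_{L^1}\le C|n-n'| .
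\]
Every multi-soliton of rate $\ga$ belongs to this family once $T$ is large enough.
\end{enumerate}
\end{theorem}

For electron holes we shall see that $\ga_0=\Lambda=0$. This leads to the following statement.

\begin{theorem}\label{th3}
Any $N$ electron holes with distinct speeds, at any positions, are the asymptotic state of a continuous solution of \eqref{VP}. The convergence is exponential in the norms of \eqref{conv} and in $L^\infty$. This solution is unique among the multi-solitons of positive rate, up to restriction of the time interval, if and only if none of the holes has a growing mode.
\end{theorem}

We do not determine which holes have growing modes, and we do not study solutions which converge more slowly than exponentially.

Section~\ref{secprel} introduces the operator $K$ and treats a single wave. Section~\ref{secerr} estimates the error made by superposing the waves, and Section~\ref{seclin} solves the linearized problem for $N$ waves. Theorem~\ref{th1} is proved in Section~\ref{secnl}, and the two other theorems in Sections~\ref{secclass} and~\ref{secholes}. The appendix contains a lemma on the trajectories in a hole.

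\section{Preliminaries for the proof of Theorem \ref{th1}}\label{secprel}

We usually drop the index $\alpha$. Formulas involving characteristics hold for each species, and $\sum q$ denotes the sum over the species with weights $q_\alpha$. The rate $\ga\in(\ga_0,\ga_*)$ is fixed. We denote by $Y_T$ the Banach space of measurable functions on $[T,\infty)\times\R$ with
\[
\|u\|_T=\operatorname*{ess\,sup}_{t\ge T}\,e^{\ga(t-T)}\|u(t)\|_{L^1(\R)}<\infty .
\]
Constants denoted by $C$ do not depend on $T$.

The end states satisfy the bound \eqref{H1}, by lower semicontinuity. They are also neutral, that is $\rho_b+\rho[\mu_j]=0$, because $\bar E_j$ tends to zero at $\pm\infty$ and $\bar E_j'$ has limits there.

\subsection{Characteristics}
Let $E$ be bounded and Lipschitz, and let $\cL_E=\p_t+v\p_x+aE\p_v$. We write $\Phi^E(t,s)(y,v)=(X,V)(t;s,y,v)$ for the solution of $\dot X=V$, $\dot V=aE(t,X)$ which equals $(y,v)$ at time $s$. These maps preserve area. With $\tau=|t-s|$,
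\begin{equation}\label{char}
|V-v|\le C\tau,\qquad |X-y-(t-s)v|\le C\tau^2,\qquad \Lip\Phi^E(t,s)\le e^{C\tau}.
\end{equation}
If $E'$ is a second such field, Gronwall's lemma gives
\begin{equation}\label{gron}
|\Phi^E(t,s)z-\Phi^{E'}(t,s)z|\le Ce^{C\tau}\sup|E-E'|,
\end{equation}
where the supremum is taken only along the $E$-trajectory of $z$ between the times $s$ and $t$.

Suppose that $\cL_Eg=\nu$, where $\nu(t)$ is a bounded family of finite measures. We shall use Duhamel's formula
\begin{equation}\label{duh}
\Phi^E(t,s)_\#\,g(s)-g(t)=\int_t^s\Phi^E(t,\sigma)_\#\,\nu(\sigma)\,d\sigma ,
\end{equation}
where $\#$ is the push-forward. If $g$ is a bounded function, continuous in time in $L^1_{loc}$, it follows by testing the equation with mollifications of the Lipschitz function $\zeta\circ\Phi^E(t,\sigma)$, $\zeta\in C_c^\infty$. If $g$ is a weakly continuous family of measures with $\|g\|_*$ locally bounded, it follows from uniqueness for the continuity equation with a Lipschitz vector field \cite[Section~8.1]{AGS}.

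\subsection{The response operator}
Let $Q(s,y,v)$ be integrable in $v$ and satisfy \eqref{H1} uniformly in $(s,y)$. In particular $|Q|\le C\jv^{-3}$ and $\int\p_vQ=0$. For $t\le s$ we define
\begin{gather*}
k[E,Q](t,x;s,y)=\sum qa\int\big(\one_{X(t;s,y,v)<x}-\one_{y<x}\big)\,\p_vQ(s,y,dv),\\
K[E,Q]u(t,x)=\int_t^\infty\!\!\int k[E,Q](t,x;s,y)\,u(s,y)\,dy\,ds ,
\end{gather*}
where $X$ is the characteristic of $E$. For $\varphi\in C_c^\infty(\R)$, an integration by parts gives
\begin{equation}\label{dual}
\int k\,\varphi(x)\,dx=\sum qa\int\Big(\int_X^y\varphi\Big)\,\p_vQ(s,y,dv)=\sum qa\int\varphi(X)\,\p_vX\;Q\,dv .
\end{equation}

\begin{lem}\label{kernel}
Let $\tau=s-t$ and $t\le t'\le s$. The kernel $k=k[E,Q]$ vanishes at $t=s$ and satisfies
\begin{gather}
\int(1+|x-y|)\,|k|\,dx\le C(1+\tau)^4,\qquad \int|\p_xk|(dx)\le C,\label{k1}\\
\int|k(t,x;s,y)-k(t',x;s,y)|\,dx\le C(1+\tau)|t-t'|.\label{k2}
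\end{gather}
If $(E',Q')$ is a second pair, $\tau\le\ell$ and $1\le R\le\infty$, then
\begin{equation}\label{k3}
\int\big|k[E,Q]-k[E',Q']\big|\,dx\le C_\ell\Big(\frac1R+\sup_{[t,s]\times[y-R,y+R]}|E-E'|+\int|Q-Q'|(s,y,v)\,dv\Big).
\end{equation}
The constants depend on the pairs only through the $W^{1,\infty}$ norms of the fields and the bounds \eqref{H1}.
\end{lem}

\begin{proof}
As a function of $x$, the difference $\one_{X<x}-\one_{X'<x}$ is, up to sign, the indicator of the interval between $X$ and $X'$. Hence \eqref{k1} and \eqref{k2} follow from \eqref{char} and \eqref{H1}. For the same reason,
\[
\int|k[E,Q]-k[E',Q]|\,dx\le C\int|X^E-X^{E'}|\,|\p_vQ|(s,y,dv).
\]
If $\jv\le R/C_\ell$, the trajectory stays in $[y-R,y+R]$ and we use \eqref{gron}. The other velocities have $|\p_vQ|$-measure at most $C_\ell/R$, and for them $|X^E-X^{E'}|\le C\ell^2$. Finally, the last expression in \eqref{dual} shows that
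\[
\int|k[E',Q]-k[E',Q']|\,dx\le Ce^{C\ell}\int|Q-Q'|\,dv.\qedhere
\]
\end{proof}

If a kernel supported in $s\ge t$ satisfies $\int|k|\,dx\le m(s-t)$, the associated operator has norm at most
\begin{equation}\label{schur}
\int_0^\infty e^{-\ga\tau}m(\tau)\,d\tau
\end{equation}
on $Y_T$. So $K[E,Q]$ is bounded on $Y_T$, uniformly in $T$. Moreover, if a family of kernels has $m(\tau)\le C(1+\tau)^4$ and $m(\tau)\to0$ for each $\tau$, then the operators tend to zero in norm.

\subsection{The linearized problem about one wave}
Let $K_j=K[E_j,F_j]$.

\begin{prop}\label{one}
The $j$th wave has finitely many decay exponents with $\re\lam\ge\ga$. If none of them has real part $\ga$, then $I-K_j$ maps $Y_0$ onto $Y_0$. In that case its kernel is isomorphic to $\cN_j(\ga)$ and has finite dimension $d_j$, and $d_j>0$ if and only if there is a decay exponent with $\re\lam>\ga$.
\end{prop}

\begin{proof}
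A Galilean change of frame preserves \eqref{H1} and \eqref{H2}, and it shifts $\lam$ in $D_\mu$ by an imaginary number. We may therefore take $c_j=x_j=0$, and we call the end states $\mu^\pm$. Then
\[
K_ju(t)=\int_0^\infty\sK(\tau)u(t+\tau)\,d\tau ,
\]
where $\sK(\tau)$ is the operator on $L^1(\R)$ with kernel $k(0,x;\tau,y)$. By \eqref{k2}, $\sK(0)=0$ and $\sK$ is locally Lipschitz in operator norm, with constant $C(1+\tau)$. Its Laplace transform $\hat\sK(\lam)=\int_0^\infty e^{-\lam\tau}\sK(\tau)d\tau$ is thus holomorphic for $\re\lam>0$. Integrating by parts in $\langle\hat\sK(\lam)u,\varphi\rangle$, we find
\begin{equation}\label{large}
\|\hat\sK(\lam)\|\le C_\sigma|\lam|^{-1},\qquad \re\lam\ge\sigma>0 .
\end{equation}

\emph{Step 1. Relation with \eqref{lin}.} Let $(g,u)\in\cN_j(\ga)$. Formula \eqref{duh} with $s\to\infty$ gives
\[
g(t)=\int_t^\infty\Phi^{E_j}(t,s)_\#\big(a\,u(s)\,\p_v\bar F_j\big)\,ds .
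\]
Conversely, for any $u\in Y_0$ this formula defines a solution of the first equation in \eqref{lin}, with $\|g(t)\|_*=O(e^{-\ga t})$ and $\rho[g]=\p_xK_ju$. Since $u(t)$ and $K_ju(t)$ are integrable, the second equation is equivalent to $u=K_ju$. Thus $\cN_j(\ga)\simeq\ker(I-K_j)$. In the same way, $\lam$ is a decay exponent if and only if $I-\hat\sK(\lam)$ is not injective.

\emph{Step 2. The end states.} Let $\sK_\pm$ correspond to the pair $(0,\mu^\pm)$. Here $X=y-v\tau$, and the kernel equals $-\sum qa\,\mu^\pm((y-x)/\tau)$. Hence $\hat\sK_\pm(\lam)$ is the convolution with an integrable function, and the Fourier symbol of $I-\hat\sK_\pm(\lam)$ is
\[
1+\sum qa\int_0^\infty\!\!\int\tau e^{-\lam\tau+i\xi v\tau}\mu^\pm(v)\,dv\,d\tau=D_{\mu^\pm}(\lam,-\xi).
\]
Wiener's lemma says that if $b\in L^1(\R)$ and $1+\hat b$ has no real zero, then $u\mapsto u+b*u$ is invertible on $L^1$. So $I-\hat\sK_\pm(\lam)$ is invertible for $\re\lam>\ga_0$.

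\emph{Step 3. The Fredholm property.} Let $\pi_\pm$ be the multiplication by $\one_{\pm x>0}$, and let $\sK'$ be any of $\sK,\sK_+,\sK_-$. By \eqref{k1} and the Kolmogorov--Riesz criterion, $\sK'(\tau)\one_{|y|\le R}$ is compact on $L^1$. As $R\to\infty$,
\[
\|\pi_\mp\sK'(\tau)\one_{\pm y>R}\|\to0,\qquad \|(\sK-\sK_\pm)(\tau)\one_{\pm y>2R}\|\to0 .
\]
The first limit comes from \eqref{k1}, and the second from \eqref{k3} and \eqref{H2}. Therefore $[\sK'(\tau),\pi_\pm]$ and $(\sK-\sK_\pm)(\tau)\pi_\pm$ are compact, and so are their Laplace transforms. It follows that, for $\re\lam>\ga_0$,
\[
(I-\hat\sK_-(\lam))^{-1}\pi_-+(I-\hat\sK_+(\lam))^{-1}\pi_+
\]
is a two-sided inverse of $I-\hat\sK(\lam)$ modulo compact operators.

We now apply the analytic Fredholm theorem \cite[Section~XI.8]{GGK}: a holomorphic family of Fredholm operators on a connected open set, invertible at one point, has index zero and a meromorphic inverse with principal parts of finite rank. By \eqref{large}, $I-\hat\sK(\lam)$ is invertible for large $|\lam|$. By Step~1, the poles in $\re\lam>\ga_0$ are exactly the decay exponents. Only finitely many of them lie in $\re\lam\ge\sigma$, for each $\sigma>\ga_0$.

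\emph{Step 4. Inversion.} Assume that there is no pole on $\re\lam=\ga$. We write
$(I-\hat\sK)^{-1}=I+\hat\sK+\hat\sK^2(I-\hat\sK)^{-1}$
and set, for $\tau\in\R$,
\[
\sG(\tau)=\one_{\tau>0}\,\sK(\tau)+\frac1{2\pi i}\int_{\re\lam=\ga}e^{\lam\tau}\,\hat\sK(\lam)^2(I-\hat\sK(\lam))^{-1}\,d\lam .
\]
The integral converges absolutely by \eqref{large}. Moving the line slightly to the left and to the right gives $\|\sG(\tau)\|\le Ce^{\ga\tau-\eta|\tau|}$ for some $\eta>0$. For $\tau<0$ we can move it to $\re\lam=+\infty$, which gives a finite sum
\begin{equation}\label{res}
\sG(\tau)=\sum_{\lam,m}\tau^me^{\lam\tau}B_{\lam,m},\qquad\tau<0 .
\end{equation}
Here $\lam$ runs over the poles with $\re\lam>\ga$, and the $B_{\lam,m}$ have finite rank.

On the line $\re\lam=\ga$, the two-sided Laplace transform of $\sG$ is $(I-\hat\sK)^{-1}-I$. By injectivity of the Fourier transform, the operator
\[
h\mapsto h(t)+\int_\R\sG(\tau)h(t+\tau)\,d\tau
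\]
is the inverse of $I-K_j$ on the space of functions on $\R\times\R$ with $e^{\ga t}\|h(t)\|_{L^1}$ bounded.

Given $h\in Y_0$, we extend it by zero, apply this inverse, and restrict to $t\ge0$. Since $K_ju(t)$ only involves later times, this solves $(I-K_j)u=h$ in $Y_0$.

Next let $u\in Y_0$ be in the kernel, and extend it by zero. Then $h=(I-K_j)u$ vanishes for $t>0$. For $t>0$ we get
\[
u(t)=\int_{-\infty}^0\sG(s-t)h(s)\,ds .
\]
By \eqref{res}, $u$ lies in the finite dimensional space spanned by the functions $t^{m'}e^{-\lam t}b$, with $m'\le m$ and $b$ in the range of $B_{\lam,m}$. In particular $u=0$ if there is no pole with $\re\lam>\ga$. If there is such a pole, the real or the imaginary part of its mode is a nonzero element of the kernel.
\end{proof}

For Theorem~\ref{th1} and Theorem~\ref{th2}(1) we are free to increase $\ga$ slightly. We may thus assume, whenever Proposition~\ref{one} is used, that no decay exponent has real part $\ga$.

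Choose $\zeta_j\in C_c^\infty((0,\infty)\times\R;\R^{d_j})$ such that, in the frame of the wave, $u\mapsto\iint u\,\zeta_j$ is an isomorphism from $\ker(I-K_j)$ onto $\R^{d_j}$. In the original frame we put
\[
p_j(u)=\iint u(t,x)\,\zeta_j(t-T,x-c_jt-x_j)\,dx\,dt,\qquad u\in Y_T .
\]
By Proposition~\ref{one} and translation invariance,
\begin{equation}\label{Aj}
\cA_j=(I-K_j,\;p_j):Y_T\to Y_T\times\R^{d_j}
\end{equation}
is an isomorphism, and the norms of $\cA_j$ and $\cA_j^{-1}$ do not depend on $T$. Product spaces carry the sum of the norms.

\section{Error produced by the superposition of the waves}\label{secerr}

Since the end states are neutral and each wave conserves charge, we have exactly
\begin{equation}\label{gauss}
\p_xE_M=\rho_b+\rho[M],\qquad \p_t\rho[M]+\p_xJ[M]=0 .
\end{equation}
However, \eqref{H2} does not say that $\p_v(\bar F-\mu^\pm)$ decays. In the Vlasov equation we therefore replace $M$ by a patched function $P$.

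Fix $\ga_1\in(\ga,\ga_*)$ and put $\delta_0=(\ga_*-\ga_1)/\kappa$. Let $b_j=(c_j+c_{j+1})/2$ for $1\le j<N$, and $b_0=-\infty$, $b_N=+\infty$. Define
\[
\Omega_j=\{(t,x):\ t\ge1,\ \ b_{j-1}-\delta_0\le x/t\le b_j+\delta_0\}.
\]
We choose smooth functions $\chi_j^0\ge0$, supported in $[b_{j-1}-\delta_0,b_j+\delta_0]$, with $\sum_j(\chi_j^0)^2=1$. Then $\chi_j^0=1$ near $c_j$, and the derivatives of $\chi_j^0$ have compact support. We set
\[
\chi_j(t,x)=\chi_j^0(x/t),\qquad P=\sum_j\chi_j^2F_j .
\]
Note that $|\nabla_{t,x}\chi_j|\le C/t$, that $0\le P\le C\jv^{-3}$, and that $P$ satisfies \eqref{H1} uniformly.

\begin{prop}\label{error}
Let $\Delta_j=|E_M-E_j|+\int\jv^2\big(|M-F_j|+|P-F_j|\big)dv$. For large $t$,
\begin{equation}\label{Delta}
\|\one_{\Omega_j}\Delta_j(t)\|_{L^1\cap L^\infty(\R)}+\|P(t)-M(t)\|_*\le Ce^{-\ga_1t}.
\end{equation}
Moreover, for every bounded Lipschitz function $u$,
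\begin{equation}\label{eqP}
\cL_{E_M+u}P=a\,u\,\p_vP+R_P,\qquad \|R_P(t)\|_*\le Ce^{-\ga_1t},
\end{equation}
where the measure $R_P$ does not depend on $u$.
\end{prop}

\begin{proof}
On $\Omega_j$ we have $x-c_it\ge\ga_1t/\kappa$ for $i<j$, and $x-c_it\le-\ga_1t/\kappa$ for $i>j$. Since
\[
M-F_j=\sum_{i<j}(F_i-\mu_i)+\sum_{i>j}(F_i-\mu_{i-1}),
\]
the bounds on $E_M-E_j$ and $M-F_j$ follow from \eqref{H2}. The bounds involving $P$ then follow from $P-M=\sum_i\chi_i^2(F_i-M)$.

Using $\cL_{E_j}F_j=0$ and $\sum_j\chi_j^2=1$, we obtain the identity in \eqref{eqP} with
\begin{equation}\label{RP}
R_P=\sum_j\chi_j^2\,a\,(E_M-E_j)\,\p_vF_j+\sum_j(F_j-M)\,(\p_t+v\p_x)\chi_j^2 .
\end{equation}
Both sums are estimated by \eqref{Delta} and \eqref{H1}.
\end{proof}

\section{The linearized problem for $N$ waves}\label{seclin}

Let $K=K[E_M,P]$, $p=(p_1,\dots,p_N)$ and $d=\sum_jd_j$.

\begin{prop}\label{glue}
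There is $C_0$ such that, for all large $T$, the map
\[
\cA=(I-K,\;p):Y_T\to Y_T\times\R^d
\]
is an isomorphism and $\|\cA^{-1}\|\le C_0$.
\end{prop}

\begin{proof}
We write $o(1)$ for an operator whose norm tends to zero as $T\to\infty$.

For $s\ge t\ge T$ we have $|\chi_j(s,y)-\chi_j(t,x)|\le C(s-t+|x-y|)/T$. By \eqref{k1} and \eqref{schur}, the commutators $[K,\chi_j]$ and $[K_j,\chi_j]$ have norm $O(1/T)$.

Next, let $(s,y)\in\Omega_j$ and $s-t\le\ell$. By \eqref{H2}, $|E_M-E_j|\le C_{R,\ell}\,e^{-\ga_1T}$ on $[t,s]\times[y-R,y+R]$. So \eqref{k3} and \eqref{Delta} give
\[
\int\big|k[E_M,P]-k[E_j,F_j]\big|\,dx\le C_\ell R^{-1}+C_{R,\ell}\,e^{-\ga_1T}.
\]
Letting $T\to\infty$ and then $R\to\infty$, we deduce from \eqref{schur} that $(K-K_j)\chi_j=o(1)$. Altogether,
\begin{equation}\label{inter}
K\chi_j-\chi_jK_j=o(1),\qquad \chi_jK-K_j\chi_j=o(1).
\end{equation}
On the support of the test function defining $p_i$, the ratio $x/t$ tends uniformly to $c_i$. Hence, for large $T$,
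\begin{equation}\label{pij}
p_i(\chi_ju)=\delta_{ij}\,p_i(u).
\end{equation}

For $h\in Y_T$ and $n=(n_1,\dots,n_N)\in\R^d$, define
\[
\mathcal B(h,n)=\sum_j\chi_j\,\cA_j^{-1}(\chi_jh,n_j).
\]
This operator is bounded uniformly in $T$, by \eqref{Aj}. From \eqref{inter} and \eqref{pij},
\[
\cA\mathcal B(h,n)=\Big(\sum_j\chi_j^2h,\;n\Big)+o(1)(h,n),\qquad
\mathcal B\cA u=\sum_j\chi_j\cA_j^{-1}\cA_j(\chi_ju)+o(1)u .
\]
Both $\cA\mathcal B$ and $\mathcal B\cA$ are therefore $I+o(1)$, which proves the proposition.
\end{proof}

\section{The nonlinear problem}\label{secnl}

\subsection{Transport from infinite time}

\begin{prop}\label{transport}
Let $T$ be large and let $u\in Y_T$ be Lipschitz, with
\begin{equation}\label{small}
\|u\|_{L^\infty}+\int_T^\infty\|u(t)\|_{L^\infty}\,dt\le1 .
\end{equation}
Put $E=E_M+u$. There is a unique function $f=f[u]$ which is transported by $\Phi^E$ and such that $\|f(t)-M(t)\|_{L^1}\to0$. It satisfies
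\begin{equation}\label{fbound}
0\le f\le C\jv^{-3},\qquad \|f(t)-M(t)\|_*\le C\big(\|u\|_T+e^{-\ga_1T}\big)e^{-\ga(t-T)} .
\end{equation}
The function $\cT(u)(t)=\int_t^\infty J[f-M](s)\,ds$ satisfies
\begin{equation}\label{T}
\p_x\cT(u)=\rho[f-M],\qquad \Lip\cT(u)\le L_0,\qquad \|\cT(u)-K[E,P]u\|_T\le Ce^{-\ga_1T}.
\end{equation}
The constants $C$ and $L_0$ do not depend on $T$ or on $u$, and in particular not on $\Lip u$.
\end{prop}

\begin{proof}
We first show that, along any characteristic,
\begin{equation}\label{vel}
\langle V(t)\rangle\le C\langle V(s)\rangle\qquad\text{for all }t,s\ge T .
\end{equation}
Let $v_*=1+\max_j|c_j|$. On a time interval where $|V|>v_*$, each function $X(t)-c_jt$ is monotone with speed at least one. The variation of $V$ on this interval is thus at most
\[
B=\max_\alpha|a_\alpha|\Big(1+\sum_j\|\bar E_j\|_{L^1}\Big).
\]
If $|V|>v_*+B$ at some time, it follows that $|V|>v_*$ at all times and that $V$ varies by at most $B$. Otherwise $|V|\le v_*+B$ at all times. This proves \eqref{vel}.

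Let $f^s(t)=P(s)\circ\Phi^E(s,t)$ and $\nu=a\,u\,\p_vP+R_P$. By \eqref{vel}, $0\le f^s\le C\jv^{-3}$, and the push-forward by the flow is uniformly bounded for $\|\cdot\|_*$. We also have
$\|\nu(s)\|_*\le C(\|u(s)\|_{L^1}+e^{-\ga_1s})$.
By \eqref{duh} and \eqref{eqP}, $f^s(t)-P(t)$ converges for $\|\cdot\|_*$ as $s\to\infty$, to
\begin{equation}\label{formula}
f(t)-P(t):=\int_t^\infty\Phi^E(t,s)_\#\,\nu(s)\,ds .
\end{equation}
The function $f$ is transported by the flow, and \eqref{fbound} follows from \eqref{Delta}. It is unique because the $L^1$ norm of the difference of two transported functions is constant.

Integrating $\cL_Ef=0$ in $v$ and using \eqref{gauss}, we get $\p_t\rho[f-M]+\p_xJ[f-M]=0$. This gives the first identity in \eqref{T}. Since also $\p_t\cT(u)=-J[f-M]$ and $|f-M|\le C\jv^{-3}$, the Lipschitz bound follows.

Finally, let $\varphi\in C_c^\infty(\R)$. Along the characteristic through $(y,v)$ at time $s$ we have $\int_t^sV\varphi(X)\,d\sigma=\int_{X(t)}^y\varphi$. So \eqref{formula} and Fubini's theorem give
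\[
\int_t^\infty\!\!\int J[f-P](\sigma,x)\,\varphi(x)\,dx\,d\sigma=\sum q\int_t^\infty\!\!\iint\Big(\int_{X(t;s,y,v)}^y\varphi\Big)\,\nu(s,dy\,dv)\,ds .
\]
By \eqref{dual}, the term $a\,u\,\p_vP$ contributes $\int\varphi\,K[E,P]u(t)\,dx$. The term $R_P$ contributes at most $C\|\varphi\|_{L^\infty}e^{-\ga_1t}$, since $|X-y|\le C\jv(s-t)$ by \eqref{vel}. The remaining part $\int_t^\infty J[P-M]\,ds$ of $\cT(u)$ is $O(e^{-\ga_1t})$ in $L^1$, by \eqref{Delta}.
\end{proof}

We look for a fixed point of $\cT$ in
\[
\cS_{\eps,T}=\{u:\ \|u\|_T\le\eps,\ \ \Lip u\le L_0+1\}.
\]
A Lipschitz function on $\R$ satisfies $\|u\|_{L^\infty}^2\le\|u\|_{L^1}\Lip u$. Hence
\begin{equation}\label{sup}
\|u(t)\|_{L^\infty}\le C\sqrt\eps\,e^{-\ga(t-T)/2},\qquad u\in\cS_{\eps,T},
\end{equation}
and \eqref{small} holds for small $\eps$. By \eqref{k3} with $R=\infty$ and \eqref{schur},
\begin{equation}\label{frozen}
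\sup_{u\in\cS_{\eps,T}}\|K[E_M+u,P]-K\|\to0\quad\text{as }\eps\to0,\text{ uniformly in }T .
\end{equation}

\subsection{The fixed point}

\begin{prop}\label{fixed}
For every small $\eps>0$ there is $T_\eps$ with the following property. If $T\ge T_\eps$ and $|n|\le\eps/(8C_0)$, there exists $u\in\cS_{\eps,T}$ such that $u=\cT(u)$ and $p(u)=n$.
\end{prop}

\begin{proof}
\emph{Step 1. A smoothing version of $K$.} The operator $K$ need not produce Lipschitz functions. Let $K^\sharp h$ be the convolution in $x$ of $Kh$ with a standard mollifier supported in $[-\delta,\delta]$, $\delta\le1$. The second bound in \eqref{k1} gives $\|K^\sharp-K\|\le C\delta$. We fix $\delta$, independently of $T$, so that this norm is at most $1/(16C_0)$. Then $(I-K^\sharp,p)$ is invertible, with inverse of norm at most $2C_0$.

By \eqref{k2}, $t\mapsto Kh(t)$ is Lipschitz with values in $L^1$, with constant $C\|h\|_T$. Together with \eqref{k1}, this gives the following bounds for $K^\sharp$ and its kernel:
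\begin{equation}\label{sharp}
\Lip K^\sharp h\le C_\delta\|h\|_T,\qquad |k^\sharp(t,x;s,y)|\le C_\delta\frac{(1+s-t)^4}{1+|x-y|}.
\end{equation}

\emph{Step 2. A map of $\cS_{\eps,T}$ into itself.} Take $\eps$ so small that \eqref{small} holds, that $2C_\delta\eps\le1$, and that the supremum in \eqref{frozen} is at most $1/(16C_0)$. For $u\in\cS_{\eps,T}$, define $\tilde u\in Y_T$ by
\begin{equation}\label{map}
\tilde u-K^\sharp\tilde u=\cT(u)-K^\sharp u,\qquad p(\tilde u)=n .
\end{equation}
By \eqref{T}, for $T\ge T_\eps$,
\[
\|\tilde u\|_T\le2C_0\Big(Ce^{-\ga_1T}+\frac{\eps}{8C_0}+|n|\Big)\le\eps .
\]
Since $\tilde u=\cT(u)+K^\sharp(\tilde u-u)$, we also get $\Lip\tilde u\le L_0+2C_\delta\eps\le L_0+1$. Thus $\tilde u\in\cS_{\eps,T}$.

\emph{Step 3. Continuity.} By Ascoli's theorem and Fatou's lemma, the convex set $\cS_{\eps,T}$ is compact for the topology of locally uniform convergence. Let $u_m\to u$ in this set. Then $p(u_m)\to p(u)$. We also have $K^\sharp u_m\to K^\sharp u$ pointwise, because \eqref{sharp} makes the contribution of large $s$ or large $|y|$ small uniformly in $m$.

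By \eqref{gron}, the flows of $E_M+u_m$ converge locally uniformly to that of $E_M+u$. They preserve area. Approximating $P(s)$ in $L^1_{loc}$ by continuous functions, we see that the corresponding functions $f_m^s(t)$ converge to $f^s(t)$ in $L^1_{loc}$, for fixed $s$ and $t$. The convergence as $s\to\infty$ in \eqref{formula} is uniform in $m$, so $f[u_m](t)\to f[u](t)$ in $L^1_{loc}$. Both bounds in \eqref{fbound} are uniform in $m$, and therefore $\cT(u_m)(t)\to\cT(u)(t)$ in $L^1_{loc}$.

Consequently, every limit point of $(\tilde u_m)$ in $\cS_{\eps,T}$ solves \eqref{map}, and so it equals $\tilde u$. The map $u\mapsto\tilde u$ is thus continuous. By the Schauder--Tychonoff theorem it has a fixed point. For this point, \eqref{map} reads $u=\cT(u)$ and $p(u)=n$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th1}]
Let $u$ be given by Proposition~\ref{fixed}, and let $f=f[u]$ and $E=E_M+u$. Then $\cL_Ef=0$. By \eqref{gauss} and \eqref{T},
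\[
\p_xE=\rho_b+\rho[M]+\rho[f-M]=\rho_b+\rho[f].
\]
The estimate \eqref{conv} follows from \eqref{fbound}, from $\|u\|_T\le\eps$ and from $\p_xu=\rho[f-M]$. It implies in particular that $E(t,\pm\infty)=0$.
\end{proof}

\section{Proof of Theorem \ref{th2}}\label{secclass}

\subsection{Comparison of two multi-solitons}

\begin{lem}\label{all}
Let $(f,E)$ be a multi-soliton of rate $\ga$, let $u=E-E_M$, and let $\eps>0$ be small. For all large $T$ we have $u\in\cS_{\eps,T}$, $f=f[u]$ and $u=\cT(u)$. Moreover $\|u\|_T\to0$ as $T\to\infty$.
\end{lem}

\begin{proof}
By \eqref{conv}, $\|u\|_T\le Ce^{-\ga T}$, and \eqref{small} holds for large $T$. Uniqueness in Proposition~\ref{transport} gives $f=f[u]$. The integrable functions $u(t)$ and $\cT(u)(t)$ have the same derivative, so they are equal. In particular $\Lip u\le L_0$.
\end{proof}

To compare two multi-solitons $(f,E)$ and $(f',E')$, we put the derivative on the flow, in the spirit of Dobrushin's estimate \cite{Dob}. Let $\varphi\in C_c^\infty(\R)$ and let $\psi$ be a primitive of $\varphi$. For fixed $t$, put $\Psi(s,y,v)=\psi(X^E(t;s,y,v))$. This function is bounded and locally Lipschitz, and $\cL_E\Psi=0$. We test the equation
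\[
\cL_E(f-f')=-\p_v\big(a(E-E')f'\big)
\]
with $\Psi$ on $[t,s_1]$. This is justified by a cutoff to $|y|\le R^2$, $|v|\le R$ with $R\to\infty$, because $f-f'$ and $(E-E')f'$ are integrable. Summing over the species and using $\rho[f-f']=\p_x(E-E')$, we obtain
\begin{multline}\label{diff}
\int(E-E')(t)\,\varphi\,dx=\sum qa\int_t^{s_1}\!\!\iint(E-E')(s,y)\,\varphi(X)\,\p_vX\;f'\,dy\,dv\,ds\\
-\sum q\iint(f-f')(s_1)\,\Psi(s_1)\,dy\,dv .
\end{multline}

If the two solutions agree at time $s_1$, then \eqref{diff} and \eqref{char} give
\[
\|(E-E')(t)\|_{L^1}\le C\int_t^{s_1}e^{C(s-t)}\|(E-E')(s)\|_{L^1}\,ds ,
\]
and they agree at all earlier times by Gronwall's lemma. Hence different values of $n$ in Proposition~\ref{fixed} give solutions which do not agree for large times. Under the assumption of part (1), we have $d>0$ by Proposition~\ref{one}. This proves part (1).

\subsection{Uniform estimates}
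From now on the $\bar F_j$ are uniformly H\"older continuous. Then $F_j$ is constant along every characteristic of $E_j$, and $\bar E_j'$ is uniformly continuous. Let
\[
\omega(t)=(\sqrt\eps+e^{-\ga_1T})\,e^{-\ga(t-T)/2}.
\]

\begin{lem}\label{uniform}
There is $\theta>0$ such that the following holds for small $\eps$ and large $T$. If $u\in\cS_{\eps,T}$ is a fixed point of $\cT$, then $f=f[u]$ and $\p_xu$ are continuous, and
\begin{equation}\label{unif}
\|f(t)-M(t)\|_{L^\infty}+\sup_x\int|f-P|(t,x,v)\,dv+\|\p_xu(t)\|_{L^\infty}\le C\omega(t)^\theta .
\end{equation}
Moreover, for every $\Lambda'>\Lambda$ there is $C'$ such that, if $\eps$ is small enough and $T$ is large enough, the field $E=E_M+u$ satisfies
\begin{equation}\label{lyap}
\Lip\Phi^E(t,s)\le C'e^{\Lambda'|t-s|},\qquad t,s\ge T .
\end{equation}
\end{lem}

\begin{proof}
Fix $\ell\ge1$ and consider a characteristic of $E$ on $[s,s+\ell]$, with $s\ge T$. By \eqref{char} it stays within $C\ell^2$ of a straight line, and $C\ell^2\le\delta_0T$ for large $T$. This line meets each of the $N$ convex sectors $b_{j-1}\le x/t\le b_j$ in an interval. So $[s,s+\ell]$ splits into at most $N$ intervals, on each of which the characteristic stays in a single $\Omega_j$.

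On such an interval, $|E-E_j|\le C\omega(s)$ along the characteristic, by \eqref{Delta} and \eqref{sup}. By \eqref{gron}, it remains within $C_\ell\,\omega(s)$ of the characteristic of $E_j$ with the same initial point.

The functions $P-F_j$ and $M-F_j$ are uniformly H\"older in $v$, and on $\Omega_j$ they are $O(e^{-\ga_1t})$ in $L^1_v$. By interpolation they are $O(\omega(t)^{\theta_1})$ pointwise on $\Omega_j$, for some $\theta_1>0$ which we take smaller than the H\"older exponent. With $\ell=1$, it follows that $P$ oscillates by at most $C\omega(s)^{\theta_1}$ along any characteristic on $[s,s+1]$.

Summing over unit intervals, we see that the continuous functions $f^s$ converge uniformly, and that
\[
|f-P|+|f-M|\le C\min\big(\omega(t)^{\theta_1},\jv^{-3}\big).
\]
Since $\p_xu=\rho[f-M]$, this gives \eqref{unif} with $\theta=2\theta_1/3$.

Now let $\Lambda<\Lambda''<\Lambda'$, so that $\Lip\Phi^{E_j}(t,s)\le C''e^{\Lambda''|t-s|}$. Choose $\ell$ such that $(C''+1)^Ne^{\Lambda''\ell}\le e^{\Lambda'\ell}$. On each of the above intervals, we compare the variational equations along the two nearby characteristics. Their coefficients are uniformly close when $\eps$ is small and $T$ is large. Indeed $\p_xu$ is small by \eqref{unif}, $\p_x(E_M-E_j)=\rho[M-F_j]$ is small by \eqref{Delta}, and $\bar E_j'$ is uniformly continuous. The differentials of the two flows over the interval then differ by at most one.

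Taking the product over the intervals, we get $|D\Phi^E(s+\ell,s)|\le e^{\Lambda'\ell}$. Iteration gives \eqref{lyap} forward in time. The backward bound follows because a $2\times2$ matrix of determinant one has the same norm as its inverse.
\end{proof}

\subsection{Regularity}
Let $(f,E)$ be a multi-soliton of rate $\ga$. Lemmas~\ref{all} and~\ref{uniform} give the first assertion of part (2) for large times. Continuity extends to all times by transport.

Assume now that $\Lambda=0$ and that the waves are smooth as in part (2). Then \eqref{lyap} holds for every $\Lambda'>0$ on the whole interval of existence, with a larger constant. Interpolating between \eqref{H2} and the assumed bounds, we obtain, for every $\beta$ and for $\pm x\ge0$,
\[
|\p^\beta\bar E_j(x)|+\jv^{5/2}|\p^\beta(\bar F_j-\mu^\pm)(x,v)|\le C_\beta e^{-c_\beta|x|},\qquad c_\beta>0 .
\]
Suppose that $u$ has $m\ge1$ continuous derivatives in $x$ and that $\|u(t)\|_{C^m}$ decays exponentially. This is true for $m=1$. By \eqref{RP}, the source $\nu=a\,u\,\p_vP+R_P$ then satisfies
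\[
|\p_{x,v}^\beta\nu(s)|\le Ce^{-cs}\jv^{-3/2},\qquad|\beta|\le m,
\]
for some $c>0$.

A derivative of $\Phi^E$ of order between $2$ and $m$ solves the variational equation with a source which is a polynomial in the lower derivatives, with bounded coefficients. By induction on the order, all these derivatives are $O(e^{\eta|t-s|})$ for every $\eta>0$. We can therefore differentiate \eqref{formula}, which reads
\[
f(t)-P(t)=\int_t^\infty\nu(s)\circ\Phi^E(s,t)\,ds.
\]
Using \eqref{vel}, we find $|\p_{x,v}^\beta(f-P)|\le Ce^{-ct}\jv^{-3/2}$ for $|\beta|\le m$. The function $P-M$ satisfies a bound of the same form. Since $\p_xu=\rho[f-M]$, our supposition holds with $m+1$.

Thus $f$ and $E$ are smooth in $(x,v)$. Smoothness in time follows from $\cL_Ef=0$ and $\p_tu=-J[f-M]$. This proves part (2).

\subsection{Classification}
Fix $\Lambda'\in(\Lambda,\ga)$. Let $u,u'\in\cS_{\eps,T}$ be two fixed points of $\cT$, with solutions $(f,E)$ and $(f',E')$. We let $s_1\to\infty$ in \eqref{diff} and write $f'=P+(f'-P)$. By \eqref{dual}, the term with $P$ is $\int\varphi\,K[E,P](u-u')(t)\,dx$. By Lemma~\ref{uniform}, the other term is at most
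\[
C\,\omega(T)^\theta\,\|\varphi\|_{L^\infty}\int_t^\infty e^{\Lambda'(s-t)}\|(u-u')(s)\|_{L^1}\,ds .
\]
Since $\Lambda'<\ga$, we obtain
\[
\|(I-K[E,P])(u-u')\|_T\le C\omega(T)^\theta\|u-u'\|_T .
\]
In view of \eqref{frozen}, we can fix $\eps$ so small that $\|(I-K)(u-u')\|_T\le\|u-u'\|_T/(2C_0)$ for all large $T$. Proposition~\ref{glue} then gives
\[
\|u-u'\|_T\le2C_0\,|p(u)-p(u')|\le C\|u-u'\|_T .
\]
So the fixed point of Proposition~\ref{fixed} is unique for each $|n|\le r_0:=\eps/(8C_0)$, and it defines $(f^{T,n},E^{T,n})$ with the stated bounds. By Lemma~\ref{all}, every multi-soliton of rate $\ga$ is a fixed point in $\cS_{\eps,T}$ with $|p(u)|\le r_0$ when $T$ is large. This proves part (3). \qed

\section{Proof of Theorem \ref{th3}}\label{secholes}

\subsection{Electron holes}
Put $w=v-c$. Define $\Gamma(H)=h(-H)$ for $H\le0$, and
\[
\Gamma(H)=\tfrac12\big(\mu(c+\sqrt{2H})+\mu(c-\sqrt{2H})\big)=\mu(c)\,e^{-H}\cosh(c\sqrt{2H}),\qquad H\ge0 .
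\]
The function \eqref{hole} is continuous and constant along the characteristics. It is therefore a solution exactly when
\begin{equation}\label{sag}
\phi''=\mathfrak n(\phi)-1,\qquad \mathfrak n(\phi)=\int\Gamma(w^2/2-\phi)\,dw .
\end{equation}
The function $\Gamma$ is Lipschitz, it is $C^1$ away from $0$, and $\Gamma'$ decays exponentially at $+\infty$. So $\mathfrak n$ is $C^1$ up to $\phi=0$, with
\[
\mathfrak n(0)=1,\qquad \mathfrak n'(0)=-\int\frac{\mu'(c+w)-\mu'(c-w)}{2w}\,dw=\kappa_c^2 .
\]
We write $W(\phi)=\int_0^\phi(\mathfrak n-1)$.

\begin{lem}\label{holewave}
An electron hole is a uniformly H\"older continuous wave with end states $\mu^\pm=\mu$.
\end{lem}

\begin{proof}
At infinity $\phi$ and $\phi''$ tend to zero, and hence so does $\phi'$. Then \eqref{sag} gives $(\phi')^2=2W(\phi)=(\kappa_c^2+o(1))\phi^2$. So $\phi$ and $\phi'$ decay exponentially.

Let $U=\sgn(w)\sqrt{(w^2-2\phi)_+}$. Then
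\[
\bar F=\mu(c+U)+h\big((\phi-w^2/2)_+\big)-h(0).
\]
The function $U$ is nondecreasing in $w$ and $|U-w|\le\sqrt{2\phi}$. It is also H\"older continuous of order $1/2$ on unit squares, uniformly. The last property gives the H\"older continuity of $\bar F$. The first two give \eqref{H1}, by the change of variable $w\mapsto U$. They also give $|\bar F-\mu|\le C\sqrt\phi\,\jv^{-4}$, and hence \eqref{H2}.
\end{proof}

The existence of holes is classical \cite{Sch}. Here is a short argument, for any $c$ satisfying \eqref{screen}. Take $h(\sigma)=\mu(c)e^{\beta\sigma}$ with $\beta<0$. Then $\Gamma$ decays exponentially at both ends, so $\mathfrak n(\phi)\to0$ as $\phi\to\infty$. Thus $W$, which is positive for small $\phi>0$, has a first positive zero $\phi_0(\beta)$.

Since $\p_\beta W>0$ for $\phi>0$, the function $\phi_0$ is increasing, and so it is differentiable almost everywhere. At a point of differentiability, $\phi_0'\,\p_\phi W+\p_\beta W=0$ shows that the zero is simple. The solution of \eqref{sag} with $\phi(0)=\phi_0$ and $\phi'(0)=0$ is then a hole.

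If $|c|\le1$, then $\Gamma$ is decreasing on $H>0$, so \eqref{screen} holds and $W>0$ on $(0,\infty)$ for $\beta=0$. Hence $\phi_0(\beta)\to\infty$ as $\beta\to0$, and the amplitudes are unbounded.

\begin{lem}\label{zero}
For every $\eta>0$, the characteristic flow of an electron hole has Lipschitz constant $O(e^{\eta|\tau|})$ over a time $\tau$.
\end{lem}

We postpone the proof to the appendix.

\subsection{End of the proof}
The Maxwellian is spectrally stable, so $\ga_0=0$, and Lemma~\ref{zero} gives $\Lambda=0$. Existence and uniform convergence follow from Lemma~\ref{holewave}, Theorem~\ref{th1} and Theorem~\ref{th2}(2).

For a hole, $\bar F$ is even and $\bar E$ is odd in $x$. So \eqref{lin} is invariant under
\[
(g,u)(t,x,v)\mapsto\big(g(-t,-x,v),\,-u(-t,-x)\big),
\]
and a hole has a growing mode if and only if it has a decay exponent.

If some hole has a decay exponent $\lam$, Theorem~\ref{th2}(1) with $\ga<\min(\re\lam,\ga_*)$ gives a continuum of multi-solitons. If no hole has one, then $d=0$ for every $\ga\in(0,\ga_*)$, by Proposition~\ref{one}. Any two multi-solitons of positive rate have a common rate in this interval. They agree for large times by Theorem~\ref{th2}(3), and then on their common domain by the backward uniqueness proved after \eqref{diff}. \qed

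\section{Appendix: Proof of Lemma \ref{zero}}

In the frame of the hole, the trajectories are those of the divergence free vector field $b(x,w)=(w,\phi'(x))$. It has a bounded derivative, it vanishes only at the origin, and it conserves $H\ge-\phi(0)$. The variational equation is $\ddot\xi=\phi''(x(t))\xi$. We distinguish three ranges of energy.

\emph{1) Energies near the minimum.} If $H\le-\phi(0)+H_1$ with $H_1$ small, the orbit stays near the origin. The variational equation is then a uniformly small perturbation of $\ddot\xi=\phi''(0)\xi$. The latter has imaginary characteristic roots, since $\phi''(0)\le0$. For small $H_1$, the growth is thus $O(e^{\eta|\tau|})$.

\emph{2) Energies near zero.} Choose $R$ such that $|\phi''|\le\eta^2$ for $|x|\ge R$. In that region, the norm $(\eta^2\xi^2+\dot\xi^2)^{1/2}$ grows at rate at most $\eta$.

Let $|H|\le H_0\le\phi(R)/2$. For $|x|\le R$ we have $w^2\ge\phi(R)$. Each crossing of $[-R,R]$ therefore takes a bounded time, and it multiplies the norm by at most a number $A$ independent of $H_0$.

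Between two crossings, the particle must reach a turning point, where $\phi=-H\le H_0$. Its speed is bounded, so the time between two crossings tends to infinity as $H_0\to0$. We fix $H_0$ so that this time exceeds $\eta^{-1}\log A$. The growth is then $O(e^{2\eta|\tau|})$.

\emph{3) The other energies.} If $-\phi(0)+H_1\le H\le-H_0$, the orbit lies in a fixed compact set on which $b\ne0$. If $H\ge H_0$, then $2H\le|b|^2\le2H+C$. In both cases, the ratio $\sup|b|/\inf|b|$ along the orbit is uniformly bounded.

Write a solution of the variational equation as $(\xi,\dot\xi)=\xi_1b+\xi_2b^\perp/|b|^2$. The field $b$ is itself a solution and the equation has trace zero. Hence $\xi_2$ is constant and $|\dot\xi_1|\le C|\xi_2|/|b|^2$. The growth is $O(1+|\tau|)$.

The bounds are uniform in each range and $\eta$ is arbitrary, so the lemma follows. \qed

\end{document}
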